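# Mild parametrization with unrestricted exponentials, and the optimal dependence on smoothness in the Yomdin–Gromov lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every family of subsets of $[0,1]^n$ definable in $\mathbb R_{\mathrm{an,exp}}$ has a uniform mild parametrization, with arbitrarily small Gevrey exponent. For $\mathbb R_{\exp}$ the bounds are polynomial in the degree, which proves a conjecture of Pila. We also show that $O((\log r)^m)$ charts suffice for a $C^r$-parametrization in dimension $m$, and that this order is optimal. The best previous bound was $O(r^m)$, even for semialgebraic families.

## 1. Introduction

Let $X\subset[0,1]^n$ have dimension at most $m$. A *chart* is a map $\varphi:(0,1)^m\to X$. It is a *$C^r$-chart* if $|\partial^\alpha\varphi|\le\alpha!$ for $|\alpha|\le r$, in the maximum norm. It is *$(A,C)$-mild* if $|\partial^\alpha\varphi|\le\alpha!\,(A|\alpha|^C)^{|\alpha|}$ for all $\alpha$.

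Pila conjectured that bounded sets definable in $\mathbb R_{\exp}$ are covered by finitely many mild charts, with bounds polynomial in $d$ for their intersections with algebraic sets of degree $d$ ([P]; see also [Y, §3.2]). He proposed this as a route to Wilkie's conjecture, which was later proved by other means [BNZ]. O-minimality alone does not give definable mild parametrizations [T].

### Previous results

* Jones, Miller and Thomas [JMT] obtained $(A,0)$-mild parametrizations of individual subanalytic sets. These cannot be uniform in families.
* Cluckers, Pila and Wilkie [CPW] covered power-subanalytic families by $r^{O(1)}$ $C^r$-charts. Van Hille [VH1] made the bound $O(r^{m^3})$.
* Binyamini and Novikov [BN] obtained $O(r^m)$ $C^r$-charts, and uniform $(A,2)$-mild charts, for subanalytic families. For semialgebraic sets their bounds are polynomial in the degree $D$. Carmon [Ca] extended the bound $\operatorname{poly}(D)\,r^m$ to analytically generated sharply o-minimal structures, which are reducts of $\mathbb R_{\rm an}$.
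* For power-subanalytic families, Van Hille [VH3] obtained $O(r^m)$ $C^r$-charts, and $(A,C)$-mild charts for every $C>1$. He reached every $C>0$ for curves [VH2] and left higher dimensions open.
* Binyamini, Carmon and Novikov [BCN] proved that $\mathbb R^{\rm RE}_{\exp}$, the expansion of $\mathbb R_{\exp}$ by restricted sine, is sharply o-minimal. They also interpolated rational points in $\mathbb R_{\rm an,exp}$ by polylogarithmically many hypersurfaces, using auxiliary complex cells of higher dimension.

To my knowledge, neither mild parametrization nor an exact $C^r$-parametrization of size polynomial in $r$ was known for general sets in $\mathbb R_{\exp}$.

### New results

**Theorem A.** *Let $(X_t)$ be a family of subsets of $[0,1]^n$ of dimension at most $m$, definable in $\mathbb R_{\rm an,exp}$.*

*(a) For every $\varepsilon>0$ there is $A$ such that each $X_t$ is covered by at most $A$ charts satisfying*
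$$|\partial^\alpha\varphi|\le\alpha!\,\big(A\log^{1+\varepsilon}(|\alpha|+2)\big)^{|\alpha|}\qquad\text{for all }\alpha .$$

*(b) There is $A'$ such that, for every $r\ge3$, each $X_t$ is covered by at most $A'(\log r)^m$ $C^r$-charts.*

*All these charts are real analytic and definable in $\mathbb R_{\rm an,exp}$.*

**Theorem B.** *Let $X\subset[0,1]^n$ have dimension at most $m$ and be definable in $\mathbb R^{\rm RE}_{\exp}$, with format $\mathcal F$ and degree $D$ in the filtration of [BCN]. Then (a) and (b) hold for $X$ with $A=\operatorname{poly}_{\mathcal F,\varepsilon}(D)$ and $A'=\operatorname{poly}_{\mathcal F}(D)$.*

For semialgebraic sets this replaces the factor $r^m$ of [BN] by $(\log r)^m$, although our charts are not semialgebraic.

**Corollary C (Pila's conjecture).** *Let $Y\subset(0,1)^n$ be definable in $\mathbb R_{\exp}$, and let $C>0$. There is $c$ such that, for every real algebraic set $V$ defined by polynomials of degree at most $d$, the set $Y\cap V$ is covered by at most $cd^c$ charts of dimension $\dim(Y\cap V)$ that are $(cd^c,C)$-mild.*

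Indeed, $V$ is the zero set of one polynomial of degree at most $2d$. So $Y\cap V$ has bounded format and degree $O_Y(d)$, and Theorem B applies.

**Theorem D.** *The order $(\log r)^m$ in (b) is optimal for every $m$, already for semialgebraic families. Statement (a) fails for $\varepsilon=0$, already for one curve definable in $\mathbb R_{\exp}$.*

**Corollary E.** *In Theorem A, suppose $1\le m<n$ and $H\ge16$. The rational points of $X_t$ of height at most $H$ lie on $O((\log\log H)^m)$ hypersurfaces of degree $O((\log H)^{m/(n-m)})$, uniformly in $t$.*

For rational points this improves [BCN, Theorem C], which gives $(\log H)^{O(1)}$ hypersurfaces of degree $O((\log H)^m)$.

Theorem B and Corollary C use results of the preprints [BCN] and [Ca], stated below. The other results do not depend on them.

### Method

We follow the scheme of [CPW] and [VH1]: write functions as analytic functions of bounded monomials, flatten the monomials by a substitution, and compose. The key point, taken from [VH1], is that Gevrey's majorant argument allows composition with no loss of class. We can therefore repeat the scheme at every level of a tower of exponentials and in every variable. The towers are modelled on [DMM], and the logarithmic scales come from [LR]. Uniformity comes from compactness, as in [PW], in a form that retains polynomial bounds.

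## 2. Two estimates

We may assume that $1/\varepsilon$ is a positive integer. Let $r\ge3$ and $\lambda=\log r$. We treat two nondecreasing weights simultaneously:

* **(M)** $w(k)=\log^{1+\varepsilon}(k+2)$;
* **(C)** $w(k)=\lambda$ for $k\le r$, and $w(k)=\infty$ for $k>r$.

A map $f$ on an arbitrary set $E\subset\mathbb R^N$ is an *$(A,w)$-map* if, near each $x\in E$, it is the restriction of a real analytic map $\tilde f$ with
$$|\partial^\alpha \tilde f(x)|\le\alpha!\,A^{k}\,w(k)^{k-1}\qquad(k=|\alpha|\ge1).$$

**Lemma 1 (composition).** *If $f$ and $g$ are $(A,w)$-maps in $N$ and $N'$ variables respectively, then $f\circ g$ is an $(N'A(1+NA),w)$-map.*

*Proof.* A Taylor coefficient of $f\circ g$ of order $k$ is a sum of products. Each product contains one coefficient of $f$, of some order $j\le k$, and $j$ coefficients of $g$, of positive orders $k_1+\dots+k_j=k$. The weights contribute
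$$w(j)^{j-1}\prod_i w(k_i)^{k_i-1}\le w(k)^{k-1}.$$
What remains is majorized by the composite of $(1-A\sum u_i)^{-1}$ with $u_i=A\tau/(1-A\tau)$, where $\tau=\sum x_i$. This composite is $(1-A\tau)/(1-A(1+NA)\tau)$. Its coefficients of order $k$ are at most $(N'A(1+NA))^k$. ∎

For a real analytic germ $g$ at $x$, let its *speed* $\operatorname{sp}(g)$ be the least $\sigma\ge1$ such that $g$ extends holomorphically to the polydisc of radius $1/\sigma$ about $x$, with $|g-g(x)|\le1$ there. In inequalities we write $g$ for $g(x)$. By the Schwarz lemma, $g$ varies by at most $\eta$ on the polydisc of radius $\eta/\operatorname{sp}(g)$, for $\eta\le1$. Hence
$$\operatorname{sp}(g_1\pm g_2)\lesssim\max_i\operatorname{sp}(g_i),\qquad
\operatorname{sp}(e^g)\lesssim\max(1,e^g)\operatorname{sp}(g).\tag{1}$$
For a coordinate function $u$,
$$\operatorname{sp}(\lambda u)=\lambda,\qquad
\operatorname{sp}(u^{-1/\varepsilon})\lesssim (u^{-1/\varepsilon})^{1+\varepsilon}\quad\text{if }0<u\le1.\tag{2}$$
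Constants in $\lesssim$ never depend on $r$, on $D$, or on the point.

Call a number $h\ge3$ *intermediate* if the weight is (C) and $\sqrt\lambda\le\log h\le2\lambda$. Put
$$\sigma(h)=\begin{cases}\lambda&\text{if $h$ is intermediate},\\ (\log h)^{1+\varepsilon}&\text{otherwise.}\end{cases}$$

**Lemma 2 (flattening).** *Let $h=\sum_{i=1}^l\pm e^{g_i}$. Suppose that at every point of a set $E$,*
$$h\ge3,\qquad e^{g_i}\lesssim h,\qquad \operatorname{sp}(g_i)\lesssim\sigma(h).$$
*Then $e^{-h}$ is an $(A,w)$-map on $E$, where $A$ depends only on $l$ and the implied constants.*

*Proof.* Fix a point and put $\sigma=\sigma(h)$. On the polydisc of radius $\eta/\sigma$, for a small constant $\eta$, the function $h$ differs from its central value by at most half that value. Cauchy's estimate gives
$$|\partial^\alpha e^{-h}|\le\alpha!\,\eta^{-k}\sigma^ke^{-h/2},\qquad k=|\alpha|.$$

For (M), use $\log h\le(1+h/k)\log(k+2)$ and $(1+x)^2e^{-x/2}\le4$ for $x\ge0$. These give
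$$\sigma^ke^{-h/2}\le(4w(k))^k\le8^kw(k)^{k-1}.$$

For (C), let $k\le r$. If $\log h\le2\lambda$, then $\sigma\le\min(\lambda,\log^2h)$, so $\sigma^ke^{-h/2}\le\lambda^{k-1}$. If $\log h>2\lambda$, then $k<\sqrt h$, so $\sigma^ke^{-h/2}\le(he^{-\sqrt h/2})^k\le3^k$. ∎

## 3. The framework

We work in two settings at once. In **Setting I**, for Theorem A, $\mathcal S=\mathbb R_{\rm an}$. In **Setting II**, for Theorem B, $\mathcal S=\mathbb R^{\rm RE}$, the real field with restricted exponential and sine. "Definable" means definable in $\mathcal S(\exp)$.

### Results used

**(I.1)** [DMM] The structure $\mathbb R_{\rm an,exp}$ is o-minimal. Every definable function is piecewise a composition of globally subanalytic functions, $\exp$ and $\log$.

**(I.2)** ([LR]; in this form [CPW, Proposition 4.4.2].) Let $f(x,y)$ be bounded and globally subanalytic, with $y$ a single variable. On each cell of a finite subanalytic partition, $f=b_1U(b_1,\dots,b_N)$. Here the functions $b_i=a_i(x)|y-\theta(x)|^{q_i}$ are bounded, $a_i$ and $\theta$ are globally subanalytic, and $q_i\in\mathbb Q$. The function $U$ is analytic and nowhere zero near the closure of the image of $(b_i)$.

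In the next two statements the input has format $\mathcal F$ and degree $D$. *Controlled* means of format $O_{\mathcal F}(1)$ and degree $\operatorname{poly}_{\mathcal F}(D)$.

**(II.1)** [BCN, Theorem A and §2] The structure $\mathcal S(\exp)$ is sharply o-minimal with sharp cell decomposition. In particular, a fixed first-order formula applied to controlled sets defines a controlled set, and each set is a union of $\operatorname{poly}_{\mathcal F}(D)$ controlled cells. Each function is given, on $\operatorname{poly}_{\mathcal F}(D)$ pieces, by compositions of $O_{\mathcal F}(1)$ functions, each of them $\exp$, $\log$ or a controlled $\mathcal S$-function. Such compositions are themselves controlled.

**(II.2)** [Ca, Theorem C] For an $\mathcal S$-function $f$ on $\mathbb R^N$, there is a cover by $\operatorname{poly}_{\mathcal F}(D)$ controlled sets, on each of which either $f=0$ or
$$f=U\prod_k|x_k-\theta_k(x_1,\dots,x_{k-1})|^{q_k}.$$
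Here the $\theta_k$ are controlled $\mathcal S$-functions, the $q_k$ are rationals of height $\operatorname{poly}_{\mathcal F}(D)$, $U$ has constant sign, and $\log|U|$ oscillates by less than $1/2$.

One further result, (II.3), is stated in §6.

### Reduction to a single point

In Setting I, an *instance* is a pair $\xi=(t,r)$, and we put $X_\xi=X_t$ and $D=2$. In Setting II, fix $\mathcal F,n,m$. An instance is then a triple $\xi=(X,D,r)$, with $X_\xi=X$ as in Theorem B and $D\ge2$ an integer. Let
$$\Omega=\{\omega=(\xi,p):p\in X_\xi\}.$$

A family of objects indexed by a subset of $\Omega$ is *sparse* if there is a constant $c$ such that, for each $\xi$, it takes at most $D^c$ values as $p$ varies. The dependence on $\omega$ need not be definable. A sparse family of subsets of $\mathbb R^N$ is *admissible* if:

* in Setting I, its members are fibres of one definable set;
* in Setting II, its members have format at most $c$ and degree at most $D^c$, for some constant $c$.

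A family of maps is admissible if the family of graphs is. An *$\mathcal S$-operation* is a family of functions $\mathbb R^N\to\mathbb R$, $N\geq0$, satisfying the same conditions with $\mathcal S$ in place of $\mathcal S(\exp)$.

Call $\Omega'\subset\Omega$ *good* if there are a constant $c$ and an admissible family of $(D^c,w)$-maps $\varphi_\omega:(0,1)^m\to X_\xi$, for $\omega=(\xi,p)\in\Omega'$, with $p$ in the image of $\varphi_\omega$.

**It suffices to prove that $\Omega$ is good.** In that case each $X_\xi$ is covered by $D^c$ charts that are $(D^c,w)$-maps. For the weight (M), this is (a). For the weight (C), cover $(0,1)^m$ by at most $(2\lceil D^c\lambda\rceil)^m$ open subcubes of side $1/\lceil D^c\lambda\rceil$ and rescale. This gives (b).

Subsets and finite unions of good sets are good. Suppose that $\Omega$ is not good. Then there is an ultrafilter $\mathcal U$ on $\Omega$ containing no good set. We will derive a contradiction.

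### The ultrapower

Let $\mathbb M=\mathbb R^\Omega/\mathcal U$. Statements about its elements, and about admissible sets and maps, are understood to hold for $\mathcal U$-almost all $\omega$. The letter $c$ denotes positive integers independent of $\omega$. Put
$$\mathcal O=\{x\in\mathbb M:|x|\le D^c\text{ for some }c\},\qquad \mathcal O_F=\mathcal O\cap F.$$

Let $K_0$ be the field of sparse elements. It contains $\mathbb R$, $D$, $\lambda$, and every integer-valued element of $\mathcal O$. Let $\Lambda\subset\mathcal O_{K_0}$ be the field of quotients of these integer-valued elements. In Setting I, $\Lambda=\mathbb Q$.

A subset of $\mathbb M$ is *closed* if it contains $K_0$ and is closed under admissible functions. The field $K_0$ is closed. A subset is *$\mathcal S$-closed* if it is closed under $\mathcal S$-operations. An $\mathcal S$-closed set $F$ is a field containing $K_0$. It is closed under $x\mapsto|x|^q$ for $q\in\Lambda$, and under $\log$ on $[1/2,2]$. Splitting off integer parts shows that $\exp(\mathcal O_F)\subset F$.

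Write $F\langle z\rangle$ for the $\mathcal S$-closure of $F\cup\{z\}$. It consists of the elements $f(a,z)$, with $f$ an $\mathcal S$-operation and $a$ a tuple from $F$. Call $F$ *logarithmic* if it is $\mathcal S$-closed and contains the logarithms of its positive elements.

Suppose that to each value of a sparse family we attach a list of at most $D^c$ objects. Choosing one object from the list for each $\omega$ gives a sparse family again. So (I.1) and (II.1) yield:

* **(F1)** Admissible sets are stable under first-order definitions. Every point of an admissible set lies in an admissible cell contained in that set.
* **(F2)** The value of an admissible function at $x$ is obtained from $x$ by finitely many $\mathcal S$-operations, exponentials and logarithms.

For (F2), note that there are only finitely many possible shapes of composition, so one shape occurs almost everywhere.

**Definition.** An element $b\in\mathcal O$ is *mild over* $\Sigma\subset\mathcal O$ if $b=f(z)$ for a finite tuple $z$ from $\Sigma$ and an admissible $(D^c,w)$-map $f$.

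By Lemma 1, this relation is transitive. Sums and products of elements of $\mathcal O$ are mild over those elements. Cauchy's estimate also gives:

* **(F3)** If $q\in\Lambda$ and $|v|\le1/(4+4|q|)$, then $(1+v)^q$ lies in $[1/2,2]$ and is mild over $\{v\}$.

**Lemma 3 (preparation).** *Let $F$ be $\mathcal S$-closed, $z\notin F$, and $0\ne b\in F\langle z\rangle$.*

1. *We have $b=a|z-\theta|^qu$ with $a,\theta\in F$, $q\in\Lambda$ and $u\in[1/2,2]$.*
2. *If $b\in\mathcal O$, then $b$ is mild over the elements of $\mathcal O$ of the form $a|z-\theta|^q$, with $a,\theta\in F$ and $q\in\Lambda$.*

*Proof in Setting I.* Write $b=f(x,z)$, with $f$ one globally subanalytic function and $x$ a tuple from $F$. If $b\in\mathcal O$, truncate $f$ so that it is bounded, and apply (I.2). Almost every $(x,z)$ lies in the same cell. Since $U$ is analytic and nonzero near a compact set, both statements follow. If $b\notin\mathcal O$, apply the first statement to $1/b$. ∎

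The proof in Setting II is in §6.

## 4. One variable

**Proposition 4.** *Let $K$ be closed, let $y\in\mathbb M$, and let $L$ be the smallest closed set containing $K$ and $y$. For every finite subset of $\mathcal O_L$ there is a single $s\in\mathcal O_L$ such that all its elements are mild over $\mathcal O_K\cup\{s\}$.*

The proof occupies this section.

### Old and new elements

Let $F$ be $\mathcal S$-closed. Call $z\neq0$ *old over $F$* if $\log|z/a|\in\mathcal O$ for some $a\in F^\times$, and *new* otherwise.

If $z$ is old, multiplying $a$ by $\pm e^j$ for a suitable integer-valued $j\in\mathcal O$ achieves $z/a\in[1/2,2]$. Multiplying further by an element of $\Lambda$ achieves $|z-a|\le D^{-c}|z|$, for any prescribed $c$.

If $z$ is new and $a\in F$, then one of $|a|,|z|$ is at most $D^{-c}$ times the other, for every $c$. In particular,
$$\max(|a|,|z|)\le2|a+z|.\tag{3}$$

**Lemma 5.** *If $z$ is new over $F$, then Lemma 3 holds with every $\theta$ equal to $0$.*

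*Proof.* Write $|z-\theta|^q$ as $|z|^q(1-\theta/z)^q$ or as $|\theta|^q(1-z/\theta)^q$, according to which ratio is small. That ratio has the form $a|z|^{\pm1}$. Apply (F3), and rescale $u$ by a real constant. ∎

### Expressions

An *expression over $\Sigma$* is a function built from variables and constants in $K_0$ by field operations and $\exp$, considered at a point with coordinates in $\Sigma$.

Whenever we apply Lemma 2, we deduce its hypotheses from (1), (2) and finitely many definable inequalities involving the expressions, with constants independent of $\omega$. These inequalities define an admissible set containing the given point, and the same deduction holds at every point of that set. Thus Lemma 2 yields mildness over $\Sigma$.

If $F$ is $\mathcal S$-closed and $a\in F$, then (2) gives:

* **(F4)** The element $a$ is the value of an expression over $\mathcal O_F$ of speed $\lesssim(1+|a|)^{1+\varepsilon}$. If $|a|\lesssim\lambda$, it is also the value of one of speed $\lambda$. In particular, if $h\geq3$ and $|a|\lesssim\log h$, it is the value of one of speed $\lesssim\sigma(h)$.

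For the first claim, use the variable $a$ itself if $|a|\le1$, and $\pm u^{-1/\varepsilon}$ with $u=|a|^{-\varepsilon}$ otherwise. For the second, use $\lambda u$ with $u=a/\lambda$.

### Adjoining an exponential

**Lemma 6.** *Let $F$ be logarithmic and $g\in F$. Then $F'=F\langle e^g\rangle$ is logarithmic, and every element of $\mathcal O_{F'}$ is mild over $\mathcal O_F$.*

*Proof.* If $e^g$ is old, then $g-\log|a|\in\mathcal O_F$ for some $a\in F^\times$. Hence $e^g\in F$, and there is nothing to prove.

Suppose $e^g$ is new. By Lemma 5, a positive element of $F'$ has the form $ae^{qg}u$ with $u\in F'\cap[1/2,2]$. Its logarithm therefore lies in $F'$.

By Lemma 5 again, it remains to treat nonzero elements $ae^{qg}\in\mathcal O$. Such an element is $\pm e^{-h}$ with $h\in F$. If $h\in\mathcal O$, the element lies in $\mathcal O_F$. Otherwise $h\ge3$. By (F4), $\log h\in F$ has an expression over $\mathcal O_F$ of speed $\lesssim\sigma(h)$. Apply Lemma 2 to $h=e^{\log h}$. ∎

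Thus exponentials require no new coordinate. It remains to find a logarithmic field at which to start. Call a logarithmic field $B\supset K$ a *base* if every finite subset of $\mathcal O_B$ is mild over $\mathcal O_K\cup\{s\}$ for some $s\in\mathcal O_B$.

### Two kinds of base

**Lemma 7.** *Suppose that $z\notin K$ and that $z-\theta$ is old over $K$ for every $\theta\in K$. Then $K\langle z\rangle$ is a base.*

*Proof.* By Lemma 3(1), every nonzero element of $K\langle z\rangle$ is old over $K$. It therefore has the form $au$ with $a\in K$ and $u\in[1/2,2]$. So the field is logarithmic.

By Lemma 3(2), it suffices to treat finitely many elements $b_i=a_i|z-\theta_i|^{q_i}\in\mathcal O$. Choose $c$ with $D^c\ge8+8|q_i|$ for all $i$. Approximating the smallest of the old elements $z-\theta_i$, we find $\theta\in K$ with
$$|z-\theta|\le D^{-c}\min_i|z-\theta_i|.$$
Choose $a\in K$ with $s=(z-\theta)/a\in[1/2,2]$. Then
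$$b_i=a_i|\theta-\theta_i|^{q_i}(1+v_i)^{q_i},\qquad v_i=\frac a{\theta-\theta_i}\,s,\qquad|v_i|\le2D^{-c}.$$
Both coefficients lie in $\mathcal O_K$, and (F3) finishes the proof. ∎

**Lemma 8.** *Suppose that $y_0,y_1,\dots$ are new over $K$ and that*
$$\ell_j:=\log|y_j|=\theta_{j+1}+y_{j+1},\qquad\theta_{j+1}\in K.$$
*Then $B=\bigcup_kK\langle y_0,\dots,y_k\rangle$ is a base.*

*Proof.* **Step 1: sizes.** Let $j\ge1$. Since $y_{j-1}$ is new, $y_j=\log|y_{j-1}/e^{\theta_j}|\notin\mathcal O$. Since $y_j$ is new, $\ell_j$ exceeds every element of $\mathcal O$. By (3),
$$|\theta_{j+1}|,\ |y_{j+1}|\le2\ell_j.\tag{4}$$
Hence $D^c|y_{j+1}|\le2\ell_j^2\le|y_j|$ for every $c$.

Consider a finite sum
$$h=a_0+\sum_{j\ge i}q_jy_j,\qquad a_0\in K,\quad q_j\in\Lambda,\quad i\ge1,\quad q_i\ne0.\tag{5}$$
The terms with $j>i$ have total size at most $|q_iy_i|/4$. By (3), applied to $a_0+q_iy_i$, every summand has size at most $4|h|$. Since $4/|q_i|\le\ell_i\le|y_i|^{1/2}$, we also get $|y_i|\le h^2$. Thus
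$$h\notin\mathcal O,\qquad \ell_j\le2\log|h|\quad(j\ge i).\tag{6}$$

**Step 2: reduction to monomials.** Put $B_k=K\langle y_0,\dots,y_k\rangle$. A *$k$-monomial* is an element $a\prod_{j\le k}|y_j|^{q_j}$ with $a\in K$ and $q_j\in\Lambda$. We claim:

* every nonzero element of $B_k$ is a $k$-monomial times an element of $B_k\cap[1/2,2]$;
* every element of $\mathcal O_{B_k}$ is mild over the $k$-monomials in $\mathcal O$.

For $k=0$ this is Lemma 5. Assume it for $k$. If $y_{k+1}$ were old over $B_k$, taking logarithms would give a sum (5) in $\mathcal O$, with coefficient $1$ on $y_{k+2}$. This contradicts (6). So Lemma 5 applies to $B_k\langle y_{k+1}\rangle$. Writing its coefficients as $k$-monomials times elements of $B_k\cap[1/2,2]$ proves the claim for $k+1$.

The first part of the claim shows that $B$ is logarithmic.

**Step 3: the coordinate.** Fix $k$ and put $s=|y_{k+3}|^{-\varepsilon}$. We show that every $k$-monomial in $\mathcal O$ is mild over $\mathcal O_K\cup\{s\}$.

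Express $y_{k+3}$ as $\pm s^{-1/\varepsilon}$, express the $\theta_j$ by the first part of (F4), and use $y_j=\pm\exp(\theta_{j+1}+y_{j+1})$. Downward induction with (1) and (4) gives expressions over $\mathcal O_K\cup\{s\}$ satisfying
$$\operatorname{sp}(y_j)\lesssim|y_j|^{1+\varepsilon}\quad(1\le j\le k+3),\qquad
\operatorname{sp}(\ell_j)\lesssim\ell_j^{1+\varepsilon}\quad(1\le j\le k+2).\tag{7}$$
The inductive step uses $|y_j|\,\ell_j^{1+\varepsilon}\lesssim|y_j|^{1+\varepsilon}$.

A $k$-monomial in $\mathcal O\setminus K$ is $\pm e^{-h}$, with $h$ as in (5) and all $j\le k+1$. Since $e^{-h}\in\mathcal O$ and $h\notin\mathcal O$, we have $h\ge3$. Put $\gamma=\log(1+|a_0|)\in K$. Then
$$h=\pm(e^\gamma-e^0)+\sum_{q_j\ne0}\pm\exp\big(\log|q_j|+\ell_j\big).$$
Each exponential here is $\lesssim h$, and each $\log|q_j|$ is a constant in $K_0$. By (F4), $\gamma$ has an expression of speed $\lesssim\sigma(h)$. To apply Lemma 2, we need such an expression for each $\ell_j$ with $i\le j\le k+1$.

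If $h$ is not intermediate, (6) and (7) provide it.

Suppose $h$ is intermediate. Then (4) and (6) give $|\theta_{j+1}|,|y_{j+1}|\le8\lambda$. By (F4), $\theta_{j+1}$ has an expression of speed $\lambda$. For $y_{j+1}$, write
$$|y_{j+1}|=\exp(\log\lambda-g),\qquad g=a'-y_{j+2},\qquad a'=\log\lambda-\theta_{j+2}\in K.$$
By (3), $|a'|,|y_{j+2}|\le2|g|$, so $g\notin\mathcal O$. Since $g\ge-\log8$, it follows that $g\ge1$. Express $a'$ by (F4), with a fresh variable, and express $y_{j+2}$ as in (7). Then $\operatorname{sp}(g)\lesssim g^{1+\varepsilon}$. As $|y_{j+1}|\ge1$, the resulting expression for $y_{j+1}$ has speed
$$\lesssim\lambda e^{-g}g^{1+\varepsilon}\lesssim\lambda .$$
So $\ell_j=\theta_{j+1}+y_{j+1}$ has an expression of speed $\lesssim\lambda=\sigma(h)$. Lemma 2 applies in both cases. ∎

### Proof of Proposition 4

If $y\in K$, take $s=0$. Otherwise put $z_0=y$. Whenever there is $\theta_j\in K$ such that $y_j=z_j-\theta_j$ is new over $K$, put $z_{j+1}=\log|y_j|$ and continue. The element $y$ is recovered from $z_j$ and $K$ by exponentials and field operations, so $z_j\notin K$.

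If the process stops, Lemma 7 gives a base $B\subset L$ containing the last $z_j$. If it does not stop, Lemma 8 gives a base $B\subset L$ containing $y$.

By (F2), a given finite subset of $\mathcal O_L$ is obtained from $B$ by finitely many $\mathcal S$-operations, logarithms and exponentials. By Lemma 6, only the exponentials require enlarging the field. So the subset lies in the top field of a finite tower
$$B=F_0\subset\dots\subset F_N,\qquad F_{i+1}=F_i\langle e^{g_i}\rangle,\quad g_i\in F_i.$$
By Lemma 6 and transitivity, it is mild over a finite subset of $\mathcal O_B$. Since $B$ is a base, the proposition follows. ∎

## 5. Proof of Theorems A and B

**Proposition 9.** *Let $K_0\subset K_1\subset\dots\subset K_m$ be closed fields, each the closure of the preceding field and one element. Let $b$ be a tuple from $\mathcal O_{K_m}$, lying in an admissible set $Z$. Then there is an admissible $(D^c,w)$-map $\varphi:(0,1)^m\to Z$ whose image contains $b$.*

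*Proof.* If $m=0$, then $b$ is sparse, and we take the constant map.

Let $m\ge1$. By Proposition 4, $b=f(a,s)$, where $a$ is a tuple from $\mathcal O_{K_{m-1}}$, $s\in\mathcal O$, and $f$ is an admissible $(D^c,w)$-map on a set $E$. By (F1), after increasing $c$ and shrinking $E$, we may assume that $f(E)\subset Z$, that the last coordinate is bounded by $D^c$ on $E$, and that $E$ is a cell.

The fibre of $E$ over $a$ is an interval $(\beta_0,\beta_1)$ or a point $\beta_0=\beta_1$. In both cases $\beta_0,\beta_1\in\mathcal O_{K_{m-1}}$. Thus $(a,\beta_0,\beta_1)$ lies in the admissible set
$$Z'=\{(x,u,v):\ |u|,|v|\le D^c,\ \ (x,u+\tau(v-u))\in E\text{ for all }\tau\in(0,1)\}.$$
By induction it lies in the image of an admissible $(D^{c'},w)$-map $(x,u,v):(0,1)^{m-1}\to Z'$. Put
$$\varphi(\tau',\tau)=f\big(x(\tau'),\ u(\tau')+\tau\,(v(\tau')-u(\tau'))\big).$$
This map is admissible, takes values in $Z$, and has $b$ in its image. By Lemma 1 it is a $(D^{c''},w)$-map. ∎

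Now let $p\in\mathbb M^n$ be the class of the function $(\xi,p)\mapsto p$. It lies in the admissible set $(X_\xi)$. By (F1), it lies in an admissible cell of dimension at most $m$. Hence all its coordinates are admissible functions of at most $m$ of them.

Proposition 9 therefore applies with $b=p$ and $Z=(X_\xi)$. Its conclusion says that some member of $\mathcal U$ is good, a contradiction. This proves Theorem A. Theorem B follows once Lemma 3 is proved in Setting II.

## 6. Lemma 3 in Setting II

Part 1 follows from (II.2). Choose the piece containing the given point, and absorb into $a$ the factors not involving $z$, together with one value of $U$ on that piece.

For part 2 we use complex cells [BN, BCN′]. Such a cell $\mathcal C\subset\mathbb C^N$ is built one coordinate at a time. Its $i$-th fibre is $\{0\}$ or one of
$$|\zeta_i|<|\rho_i^+|,\qquad0<|\zeta_i|<|\rho_i^+|,\qquad|\rho_i^-|<|\zeta_i|,\qquad|\rho_i^-|<|\zeta_i|<|\rho_i^+|.$$
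The radii $\rho_i^\pm$ are nonvanishing holomorphic functions of the preceding coordinates. The extension $\mathcal C^\delta$ replaces $\rho_i^+$ by $\rho_i^+/\delta$ and $\rho_i^-$ by $\delta\rho_i^-$. The set $\mathbb R_+\mathcal C$ consists of the points whose coordinates in non-point fibres are positive. Cells and maps are *real* if the radii and maps are real at real points. A map $\psi$ is *prepared* if
$$\psi_i=\pm\zeta_i^{\nu_i}+\vartheta_i(\zeta_1,\dots,\zeta_{i-1}),$$
with $\nu_i$ a nonzero integer and $\vartheta_i$ holomorphic.

**(II.3)** [Ca, Theorem A] Let $\Gamma\subset\mathbb R^N$ be $\mathcal S$-definable, of format $\mathcal F$ and degree $D$, and let $0<\delta<1/2$. There are $\operatorname{poly}_{\mathcal F}(D,1/\delta)$ real prepared maps $\psi:\mathcal C^\delta\to\mathbb C^N$ such that $\psi(\mathbb R_+\mathcal C^\delta)\subset\Gamma$ and the sets $\psi(\mathbb R_+\mathcal C)$ cover $\Gamma$. The maps and radii are controlled $\mathcal S$-functions, with bounds independent of $\delta$.

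(The statement in [Ca] uses hyperbolic extensions $\mathcal C^{\{\sigma\}}$. These contain $\mathcal C^\delta$ when $\sigma$ is a small constant multiple of $\delta$.)

Let $u(\zeta)$ be the tuple of all ratios $\zeta_i/\rho_i^+$ and $\rho_i^-/\zeta_i$ for which the radius is present. Its entries have modulus less than $1$ on $\mathcal C$.

**Lemma 10.** *Let $g$ be holomorphic on a real cell $\mathcal C^\delta\subset\mathbb C^N$, with $|g|\le1$ on $\mathbb R_+\mathcal C^\delta$. Suppose that $g$ and the radii have format $\mathcal F$ and degree $D\geq2$, and that $\delta\le D^{-c}$ for a sufficiently large $c=c(\mathcal F)$. Then $g=\Phi\circ u$ on $\mathcal C$, where $\Phi$ is holomorphic and bounded by $(7e)^N$ on the polydisc of radius $3/2$.*

*Proof.* **One variable.** Let $g\not\equiv0$ be a controlled holomorphic function on an annulus about $0$, with $|g|\le1$ on the positive ray. Sharp o-minimality gives $P=\operatorname{poly}_{\mathcal F}(D)$ such that, on each circle, $g/|g|$ takes almost every value at most $P$ times. So $\arg g$ has total variation at most $2\pi P$ on each circle.

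Put $v(t,\phi)=\log^+|g(e^{t+i\phi})|$. Let $I(t)$ and $M(t)$ be its mean and maximum over $\phi$. The Cauchy–Riemann equations show that $I$ is $P$-Lipschitz. The sub-mean inequality on unit discs then gives $M(t)\le4(I(t)+P)$.

On the rectangle $|t'-t|\le T$, $0\le\phi\le2\pi$, the subharmonic function $v$ vanishes on the sides $\phi=0$ and $\phi=2\pi$. Compare it with the harmonic function $\cosh((t'-t)/3)\cos((\phi-\pi)/3)$, whose cosine factor is at least $1/2$. This gives
$$M(t)\le4e^{-T/3}\max M(t\pm T)\le16e^{-T/3}\big(M(t)+P(T+1)\big).$$
Take $T$ to be a large constant multiple of $\log(P+2)$. Then $M(t)\le1$. Thus $|g|\le e$ on every circle at logarithmic distance more than $T+1$ from the boundary.

**Boundedness on the cell.** We show by induction on $N$ that $|g|\le e^N$ on $\mathcal C^{1/2}$. We may assume the last fibre is not a point. Let $\mathcal C'$ be the base of $\mathcal C$. Over $\zeta'\in\mathbb R_+\mathcal C'^{\,\delta}$, the one-variable estimate gives $|g|\le e$ on the $1/2$-extension of the last fibre, including its boundary circles.

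A puncture at $0$ or $\infty$ is therefore removable over these $\zeta'$. It is removable over all $\zeta'$, by the identity theorem applied to the Laurent coefficients. By the maximum principle, it now suffices to bound the functions
$$g(\zeta',\kappa\rho_N^+(\zeta')),\ \ |\kappa|=2,\qquad\text{and}\qquad g(\zeta',\kappa\rho_N^-(\zeta')),\ \ |\kappa|=\tfrac12.$$
These are controlled, uniformly in $\kappa$, and bounded by $e$ on $\mathbb R_+\mathcal C'^{\,\delta}$. The induction hypothesis applies to them after division by $e$.

**Laurent expansion.** Write
$$g=\sum_{k\ge0}g_k(\zeta')\,(\zeta_N/\rho_N^+)^k+\sum_{k\ge1}g_{-k}(\zeta')\,(\rho_N^-/\zeta_N)^k,$$
omitting the nonconstant terms that belong to an absent radius. Cauchy's estimate gives $|g_{\pm k}|\le e^N2^{-k}$. Replace the two ratios by independent variables of modulus less than $3/2$. The resulting function is holomorphic and bounded by $7e^N$. Repeat this for $\zeta_{N-1},\dots,\zeta_1$, carrying the new variables as parameters. ∎

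To prove Lemma 3(2), divide $b$ by a power of $D$ and truncate. We may then assume $b=f(a,z)$, where $f$ is an $\mathcal S$-operation in $N$ variables with $|f|\le1$, and $a$ is a tuple from $F$.

Apply (II.3) to the graph of $f$, with $\delta=D^{-c}$ small enough for Lemma 10. This is possible because the degrees of the maps do not depend on $\delta$. Choose $\psi$ and $\zeta\in\mathbb R_+\mathcal C$ with $\psi(\zeta)=(a,z,b)$. The choice of $\psi$ is sparse.

The last fibre is a point, since the image of the positive part lies in a graph. Thus $b=g(\zeta_1,\dots,\zeta_N)$, where $g=\psi_{N+1}$ satisfies the hypotheses of Lemma 10. On a non-point fibre, $\psi_i$ is generically $|\nu_i|$-to-one, so $\nu_i\in\mathcal O$ by sharp o-minimality. Solving successively for the coordinates gives
$$\zeta_1,\dots,\zeta_{N-1}\in F,\qquad\zeta_N=|z-\theta|^{1/\nu_N}\quad\text{with }\theta\in F.$$
Hence each entry of $u(\zeta)$ has the form required in Lemma 3(2).

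Finally, the restriction of $\Phi$ to $u(\mathbb R_+\mathcal C)$ is admissible, because its graph is the image of $\mathbb R_+\mathcal C$ under $(u,g)$. The function $\Phi$ itself need not be definable. By Cauchy's estimate, this restriction is an $(O(1),w)$-map, with $\operatorname{Re}\Phi$ as its real analytic extension. So $b$ is mild over the entries of $u(\zeta)$. This proves Lemma 3, and with it Theorem B. ∎

## 7. Proof of Theorem D

The first part is a finite-order version of the hyperbolic obstruction in [BN, §1.2]. Let
$$X_t=\{(x,y)\in[0,1]^{2m}:x_iy_i=t\text{ for all }i\},\qquad t=2^{-r}.$$
Take a $C^r$-chart of $X_t$, a point of its domain, and a coordinate direction. Let $P$ and $Q$ be the Taylor polynomials of degree $r$ of $x_i$ and $y_i$ in that direction. Their coefficients have modulus at most $1$, and $PQ-t$ vanishes to order $r+1$. So for complex $|\zeta|\le1/4$,
$$|P(\zeta)Q(\zeta)-t|\le\sum_{k=r+1}^{2r}(k+1)4^{-k}<2^{-r}=t.$$
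Hence $0<|P|<2$ on this disc, and $\log(2/|P|)$ is positive and harmonic there. By Harnack's inequality, its logarithm has gradient at most $8$ at the origin.

Thus every partial derivative of $\log\log(2/x_i)$ along the chart is at most $8$ in modulus, and this function oscillates by at most $8m$ on the chart. On $X_t$, these $m$ functions map onto a cube of side $\log(r+1)$. Comparing volumes, at least
$$\big(\log(r+1)/(8m)\big)^m$$
charts are needed.

For the second part, suppose that $\{(x,e^{-1/x}):0<x<1\}$ is covered by finitely many charts as in (a) with $\varepsilon=0$. Each extends smoothly to $[0,1]$, and one of them reaches $(0,0)$ at an endpoint. Its first component is Lipschitz, so its second component is flat at that endpoint. Since $\sum1/(k\log(k+2))$ diverges, the Denjoy–Carleman theorem forces the second component to vanish identically. This is impossible. ∎

## 8. Proof of Corollary E

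We use the determinant method of [BP]. Put
$$d=\lceil C(\log H)^{m/(n-m)}\rceil,\qquad\mu=\binom{n+d}{n},\qquad r=\lfloor(\mu/2)^{1/m}\rfloor\asymp d^{n/m},$$
with $C=C(n)$ large. Apply Theorem A(b), and cut the domain of each chart $\varphi$ into cubes of side $1/(2m)$. This gives $O((\log\log H)^m)$ pieces.

For $|\gamma|\le d$, the Taylor coefficients of $\varphi^\gamma$ up to order $r$ are majorized by those of $\prod_i(1-\tau_i)^{-d}$. So those of order $k$ are at most $2^{md+k}$. On each piece, $\varphi^\gamma$ therefore differs from its central Taylor polynomial of degree $r-1$ by at most $2^{md-r}$.

Take $\mu$ rational points $p_j$ of height at most $H$ in the image of one piece. The matrix $(p_j^\gamma)_{j,\,|\gamma|\le d}$ has entries bounded by $1$. It is entrywise within $2^{md-r}$ of a matrix of rank at most $r^m\le\mu/2$. So all its singular values are at most $\mu$, and at least half of them are at most $\mu2^{md-r}$. For large $C$, its determinant satisfies
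$$|\Delta|\le\mu^\mu2^{(md-r)\mu/2}<H^{-nd\mu}.$$
Clearing denominators shows that $\Delta=0$. Since this holds for every choice of $\mu$ points, all rational points of height at most $H$ in the image of the piece lie on one hypersurface of degree at most $d$. ∎
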